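# The stable commutator length of a Dehn twist, via ideal triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an elementary proof that a Dehn twist on a closed surface of genus $g\ge2$ has stable commutator length at least $1/(18g-6)$. Earlier proofs rest on Seiberg–Witten theory. We replace it by Stokes' theorem and an area estimate in an ideal triangle. The constant improves slightly, to $5/(88g-28)$.

## 1. Introduction

Let $S$ be a closed connected oriented surface of genus $g\ge2$. Let $t_a$ be the Dehn twist about an essential simple closed curve $a$, separating or not. Write $\operatorname{cl}$ for commutator length in the mapping class group, and put $\operatorname{scl}(t_a)=\lim \operatorname{cl}(t_a^n)/n$. For $g=2$ the limit is over multiples of $10$.

**Known results.** The main theorem of Korkmaz [10] is
$$\operatorname{scl}(t_a)\ge \frac1{18g-6}.$$
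For $g=2$ it reads $\operatorname{scl}(t_a^{10})\ge 1/3$. Endo and Kotschick [7] had proved it for separating curves. Braungardt and Kotschick [3] reproved it, and Kotschick [12] extended it to positive multitwists.

All these proofs build a Lefschetz fibration $X$ over a surface of genus $h$. They give $X$ a symplectic structure and apply the Kotschick–Li inequality $c_1^2(X)\ge 2(g-1)(h-1)$ [11, 14]. The difficulty lies in that inequality, which depends on Taubes' construction of pseudoholomorphic curves from solutions of the Seiberg–Witten equations.

Without gauge theory, Bestvina, Bromberg and Fujiwara [2] obtain positivity, but not this constant. Monden [16] and Calegari–Monden–Sato [4] treat hyperelliptic mapping class groups, and so obtain better bounds for $g=2$. Baykur [1] treats twists about boundary components.

**What is new.** We prove the full theorem without gauge theory, symplectic structures or holomorphic curves. Beyond basic topology, we use the Hirzebruch signature formula (as the earlier proofs do) and three standard facts about geodesic laminations, stated in §3.

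**Theorem.** *If $n\ge1$ and $t_a^n$ is a product of $h$ commutators, then*
$$n\le 12gh+12+\tfrac75(g-1)(4h+2).$$
*Consequently*
$$\operatorname{scl}(t_a)\ge\frac{5}{88g-28}>\frac1{18g-6}.$$

To my knowledge the constant is also new for $g\ge3$.

**The idea.** We must bound $e^2$, where $e$ is the Euler class of the tangent bundle along the fibres of $X$. If a power of a line bundle is trivial on each of two open sets covering a space, then its real Euler class has square zero. A maximal geodesic lamination provides two such trivializations on a fibre. We show that one can pass from one lamination to another at a cost bounded linearly in $g$. The base is a polygon with $4h+2$ sides, and we pay this cost once for each side.

**Credit.** Section 2 is the elementary half of Korkmaz's argument, reproved here. Bounding a characteristic number side by side around a polygon goes back to Milnor [15]. Controlling $e$ through the circle at infinity is Morita's idea [17]. The hexagons below are analogues of the $4g-4$ zeros of a quadratic differential. I recall the idea of using those zeros in a Milnor–Wood approach to the signature from work of Hamenstädt (compare [9]).

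## 2. Reduction to a bound on the Euler class

Fix a hyperbolic metric on $S$ and make $a$ geodesic. Let $N$ be a thin collar around $a$; we say how thin in §5. Let $\Delta\subset\mathbb C$ be the closed unit disc. Choose a real polynomial $P$ of degree $n$, with $n$ distinct roots in $(-1,1)$ and $|P|<1$ on $\Delta$. Define the *neck*
$$K=\{(x,y,z)\in\Delta^3: xy=P(z)\}.$$
Its regular fibres over $z\in\Delta$ are annuli, which are rotated by the circle action $(e^{i\theta}x,e^{-i\theta}y,z)$.

Glue $K$ to $(S\setminus\operatorname{int}N)\times\Delta$ along the solid tori $|x|=1$ and $|y|=1$, matching this action with the rotations of $N$. The result is a Lefschetz fibration over $\Delta$ with $n$ critical points and boundary monodromy $t_a^n$ (see [8, Ch. 8]). By hypothesis we can cap it off with an $S$-bundle over a genus $h$ surface with one boundary circle. This gives a closed oriented Lefschetz fibration $f:X\to\Sigma$, with $\Sigma$ of genus $h$ and
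$$\chi(X)=4(g-1)(h-1)+n.$$

The group $\pi_1X$ is generated by the fundamental group of a fibre and lifts of $2h$ loops in $\Sigma$. Hence $b_1\le 2g+2h$, and
$$b_2=\chi-2+2b_1\le 4gh+n+2.$$
Over the intervals between consecutive roots of $P$, the circles $|x|=|y|$ sweep out the standard chain of $n-1$ spheres of square $-2$. Consecutive spheres meet transversely once, and the others are disjoint. Their intersection matrix is negative definite, so the signature satisfies
$$\sigma\le b_2-2(n-1)\le 4gh-n+4.$$

Choose an almost complex structure on $X$ which is standard near the critical points and makes $df$ complex linear. The line bundle $L=\Lambda^2_{\mathbb C}TX\otimes f^*T^*\Sigma$ equals $\ker df$ away from the critical points. Let $e$ be its Euler class, and write $e^2$ for $\langle e\cup e,[X]\rangle$. Since $c_1(X)=e+f^*c_1(\Sigma)$, the signature formula gives
$$3\sigma+2\chi=c_1^2(X)=e^2+8(g-1)(h-1).$$
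Thus $e^2=3\sigma+2n$, and therefore
$$n\le 12gh+12-e^2. \tag{1}$$
It remains to prove the following.

**Proposition.** $|e^2|\le\frac75(g-1)(4h+2)$.

## 3. The two fields of a lamination

In §3 and §4, $S$ is any closed oriented hyperbolic surface of genus $g$, with area form $\omega$. We work equivariantly in the universal cover $\mathbb H^2$.

### Fields

A *field* on a subset of $S$ is a choice of tangent direction modulo $\pi/6$ at each point. Equivalently, it is a unit section of $(TS)^{\otimes12}$. We write $e^{i\theta}w$ for the direction $w$ rotated through the angle $\theta$.

A smooth field $w$ has a *connection form* $\alpha$, defined by $\nabla w=i\alpha w$ for any local unit vector field representing it. We have $d\alpha=\omega$, and rotating $w$ through $\theta$ adds $d\theta$ to $\alpha$.

For $\xi\in\partial\mathbb H^2$, let $\alpha_\xi$ be the connection form of the field pointing to $\xi$. In the upper half-plane with $\xi=\infty$, it is the unit covector $dx/y$. Hence
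$$\alpha_\xi\wedge\alpha_\eta=\sin\angle(\xi,\eta)\;\omega, \tag{2}$$
where $\angle$ is the oriented visual angle. Since $1/y=\int_y^\infty dy'/y'^2$, every geodesic segment $J$ satisfies
$$\int_J|\alpha_\xi|=\text{area of the triangle with base $J$ and apex $\xi$}. \tag{3}$$

### Laminations

A geodesic lamination is a closed union of disjoint simple geodesics, called leaves. Its *ends* are the endpoints in $\partial \mathbb H^2$ of its lifted leaves. We use three standard facts [5, 6].

* **(a)** Every lamination lies in a maximal one. The complement of a maximal lamination in $S$ consists of $4g-4$ open ideal triangles, each of area $\pi$.
* **(b)** Along a path of hyperbolic metrics, the circles at infinity are canonically and continuously identified. So a lamination can be transported along the path by following the ends of its leaves.
* **(c)** There is a maximal lamination $\lambda$ in which every half-leaf is dense. For example, take a quadratic differential with simple zeros, and straighten its foliation in a direction without saddle connections [13].

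If a maximal lamination $\mu$ shares an end with $\lambda$, then it contains the limit set of a half-leaf of $\lambda$. That limit set is $\lambda$, so $\mu=\lambda$.

Call the leaves and open triangles of a maximal lamination in $\mathbb H^2$ its *tiles*. Pairwise disjoint triangles cannot converge to a nondegenerate triangle, and a limit of leaves is a leaf. Therefore:

$(*)$ *If $p_k\to p$, then along a subsequence either the tile containing $p_k$ is constant, or its set of ends converges to the pair of ends of a leaf through $p$.*

### Hexagons and spikes

Let $\mu$ be maximal. In each triangle, cut off the three vertices by three disjoint geodesic segments, called *cuts*. This leaves an open *hexagon* and three *spikes*. Let $V$ be the union of the hexagons, and let $U=S\setminus V$. Define fields $u$ on $U$ and $v$ on $V$ as follows.

* On a leaf, $u$ is the tangent line. On a spike, $u$ is the line pointing to the ideal vertex of the spike.
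* On a hexagon, $v$ is the mean of the three directions pointing to the vertices of its triangle.

These are defined modulo $\pi$ and $2\pi/3$ respectively, so both determine fields. Clearly $v$ is continuous, and $u$ is continuous by $(*)$. By (b), the same argument gives joint continuity when the metric and the cuts vary continuously.

The key observation is that two laminations can use the same hexagons.

**Lemma 1.** *Let $\mu,\mu'$ be maximal laminations with no common end. Each triangle $T$ of $\mu$ has a unique partner $T'$ of $\mu'$ whose vertices alternate with those of $T$, and vice versa. Use the hexagons $T\cap T'$ for both laminations. Then their fields are related by*
$$u'=e^{i\varphi}u,\qquad v'=e^{i\psi}v,\qquad |\varphi|<\frac\pi2,\quad|\psi|<\frac\pi3,$$
*where $\varphi$ and $\psi$ are continuous in the point and the metric.*

*Proof.* Let $T$ have vertices $\xi_1,\xi_2,\xi_3$, and suppose it has no partner. For $p\in\overline T$, the ends of the $\mu'$-tile containing $p$ divide the circle into two or three arcs. The $\xi_i$ are not all in one arc, because the tile meets $\overline T$. They are not in three different arcs, by assumption. So exactly one $\xi_i$ is alone in its arc; give $p$ the colour $i$.

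By $(*)$ the colour is locally constant, hence constant on $\overline T$. But colour $i$ cannot occur on the side opposite $\xi_i$, since a tile meeting that side separates its two ends. This contradiction shows that a partner $T'$ exists. It is unique, because any other triangle of $\mu'$ lies beyond a side of $T'$, where there is only one $\xi_i$. The same holds with $\mu$ and $\mu'$ exchanged.

Next we show that the *lines* $u(p)$ and $u'(p)$ differ at every $p\in U$. The geodesic along $u(p)$ has at least one end belonging to $\mu$, and both if $p\in\mu$. The same holds for $u'$ and $\mu'$. This settles the case $p\in\mu\cup\mu'$.

Otherwise $p$ lies in a spike of some $T$, say at $\xi_1$, and in a triangle $T''\ne T'$ of $\mu'$. The side of $T'$ cutting off $\xi_1$ separates $T''$ from $\xi_2$ and $\xi_3$. The geodesic along $u(p)$ runs from $\xi_1$ to the arc between $\xi_2$ and $\xi_3$, so it does not end at a vertex of $T''$. The geodesic along $u'(p)$ does.

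We can therefore define $\varphi+\pi/2\in(0,\pi)$ to be the counterclockwise angle from the line $u$ to the line $u'$. On $T\cap T'$, define $\psi+\pi/3\in(0,2\pi/3)$ to be the mean of the three counterclockwise angles from a vertex of $T$ to the next vertex of $T'$. Since $\pi/2$ and $\pi/3$ are multiples of $\pi/6$, these functions have the stated properties. ∎

## 4. The cost of changing the lamination

Let $\mu,\mu'$ be as in Lemma 1. Suppose each comes with large hexagons, whose cuts lie beyond those of the common hexagons $T\cap T'$. The *transition* from $\mu$ to $\mu'$ is the following path of data $(U,V,u,v)$.

1. **Shrink** the hexagons of $\mu$ to the common ones, sliding the endpoints of the cuts along the leaves at constant speeds.
2. **Rotate** the fields through $e^{it\varphi}u$ and $e^{it\psi}v$, for $0\le t\le1$.
3. **Grow** the common hexagons to those of $\mu'$, in the same way as in stage 1.

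The transition depends continuously on the metric.

Now regard $U$ and $V$ as subsets of $(\text{time interval})\times S$, with the connection and $\omega$ pulled back from $S$. Let $A$ and $B$ be the connection forms of $u$ and $v$. Let $Q$ be the surface traced by the boundaries of the hexagons, each hexagon being counted separately, and orient it as the boundary of $V$. Define the *cost*
$$I=\int_U A\wedge\omega+\int_V B\wedge\omega-\int_Q A\wedge B. \tag{4}$$
This involves derivatives of $u$ only in the time direction and along $Q$, where $u$ is piecewise smooth. It does not depend on the parametrization of time.

**Lemma 2.** *Every transition satisfies $|I|\le\frac75\pi^2(4g-4)$.*

*Proof.* We bound the contribution of one triangle $T$. Let $H=T\cap T'$, and write $\alpha_i=\alpha_{\xi_i}$. Let $s_1,s_2,s_3$ be the areas of the spikes of $T\setminus H$, and let $s$ be their sum. Then $H$ has area $\pi-s$, and the spikes of $T'\setminus H$ also have total area $s$.

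For the fields of $\mu$, we have $A=\alpha_i$ on the $i$-th spike, $A=0$ along leaves, and $B=\frac13(\alpha_1+\alpha_2+\alpha_3)$.

*Shrinking and growing.* The fields do not turn at any fixed point of $S$, so the first two integrals vanish. Only the moving cuts contribute to the third. On the cut at $\xi_1$, formula (2) gives
$$A\wedge B=\tfrac13\big(\sin\angle(\xi_1,\xi_2)+\sin\angle(\xi_1,\xi_3)\big)\,\omega.$$
Inside $T$ the two sines have opposite signs, so the coefficient has absolute value at most $1/3$. Each cut sweeps once over part of its spike. Hence shrinking contributes at most $s/3$ in absolute value, and so does growing.

*Rotating.* The first two integrals contribute at most $\frac\pi2s$ and $\frac\pi3(\pi-s)$. For the third, apply (3) to the sides of $H$. The integral of $|\alpha_i|$ over the $i$-th cut is $s_i$. Over the rest of $\partial H$ it is $s_i+\operatorname{area}H$. Hence
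$$\int_{\partial H}|A|=s,\qquad \int_{\partial H}|B|\le(\pi-s)+\frac23s=\pi-\frac s3.$$
The same bounds hold for the forms $A',B'$ of $\mu'$. So they also hold, as upper bounds, for $A_t=(1-t)A+tA'$ and $B_t=(1-t)B+tB'$.

On $[0,1]\times\partial H$, the rotating fields have connection forms $A_t+\varphi\,dt$ and $B_t+\psi\,dt$. Their product is $dt\wedge(\varphi B_t-\psi A_t)$. Its integral has absolute value at most $\frac\pi2(\pi-\frac s3)+\frac\pi3s$.

*Total.* Since $s\le\pi$, the contribution of $T$ is at most
$$\frac{2s}3+\frac\pi2s+\frac\pi3(\pi-s)+\frac\pi2\Big(\pi-\frac s3\Big)+\frac\pi3s
=\frac{5\pi^2}6+\frac{\pi+2}3\,s
\le\Big(\frac76+\frac2{3\pi}\Big)\pi^2<\frac75\pi^2.$$
There are $4g-4$ triangles. ∎

## 5. Proof of the Proposition

### Step 1. Cutting up the base

In $\Sigma\setminus\Delta$ take a standard wedge of $2h$ loops, and add one edge from its vertex to $\Delta$. Thicken this to a disc $D_0$ around the vertex, a disc $D_1$ slightly larger than $\Delta$, and $2h+1$ bands. Each band is ruled by arcs parallel to its edge, and each ruling arc has at least one endpoint on $D_0$.

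The closure of the complement is a disc $D$. Its boundary consists of $4h+2$ ruling arcs, together with arcs of $\partial D_0$ and $\partial D_1$.

Choose a smooth family of hyperbolic metrics on the fibres over $\Sigma\setminus\operatorname{int}\Delta$ as follows.

* Over $\partial\Delta$, keep the fixed metric on $S\setminus N$, and make the annuli of the neck isometric to $N$, compatibly with rotations. Each fibre is then $S$ cut along $a$ and reglued with a twist.
* Over $D$ and the bands, make the metric constant on $D$ and along each ruling arc. To do so, collapse $D$ and each ruling arc to a point. This is a homotopy equivalence onto a wedge of circles, so we can pull back the bundle and a family of metrics from that wedge.
* Extend over the rest, using that the space of hyperbolic metrics on $S$ is contractible.

Regard $L$ as an oriented plane bundle, with a metric extending these.

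### Step 2. Two fields outside $D$

Let $Y=f^{-1}(\Sigma\setminus\operatorname{int}D)$. We construct an open set $V\subset Y$, with complement $U$, and continuous fields $u$ on $U$ and $v$ on $V$. Here a field is a unit section of $L^{\otimes12}$.

By (a), choose a maximal lamination $\nu\supset a$. Twisting along $a$ preserves $\nu$ and its triangles. So $\nu$ is defined in all fibres over $\partial\Delta$, and by (b) in all fibres over $D_1\setminus\operatorname{int}\Delta$. In the fibres over $D_0$, use the lamination $\lambda$ of (c).

The hyperbolic surface over a ruling arc now receives one lamination from each endpoint. At least one of them is a copy of $\lambda$. So the two laminations either coincide or have no common end, and the same alternative holds across the whole band.

The *hexagon of size $R$* in an ideal triangle is the fully symmetric one whose three sides on leaves have length $R$. By compactness, we can choose $R$ so large that its cuts lie beyond those of all the common hexagons arising over the bands. Use size $R$ over $D_0$ and $\partial D_1$, and let the size decrease continuously to $1$ over $\partial\Delta$. By §3, this defines $(U,V,u,v)$ over $D_0$ and over $D_1\setminus\operatorname{int}\Delta$.

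Along each ruling arc use the transition of §4, or constant data if the two laminations coincide.

It remains to fill in $\Delta$. The closed leaf $a$ is not a side of a triangle of $\nu$, and $u$ is tangent to $a$. So we may take $N$ so thin that it misses the closed hexagons of size $1$, and that the line $u$ is nowhere perpendicular to the circles of $N$. This condition involves only $\nu$ and the fixed metric on $S$. Use constant data on $(S\setminus N)\times\Delta$, and put the neck $K$ in $U$.

The generator $\zeta=(ix,-iy,0)$ of the circle action defines a nowhere vanishing section of $L$ on all of $K$. Indeed, near a critical point it corresponds to $\pm iP'(z)\,\partial_x\wedge\partial_y\otimes dz$. On $\partial K$ we have $u=e^{i\theta}\zeta/|\zeta|$, with $\theta$ continuous and $|\theta|<\pi/2$. Extending the real function $\theta$ over $K$ extends $u$.

### Step 3. Stokes' theorem

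Choose a metric connection on $L$ which is pulled back from the Levi-Civita connection on $f^{-1}(D)=D\times S$. Write its curvature as $i\omega$, so that $e=-[\omega]/2\pi$. On $D\times S$, the form $\omega$ is the area form of $S$, so $\omega\wedge\omega=0$ there. Hence
$$4\pi^2e^2=\int_Y\omega\wedge\omega.$$

Put $M=\partial Y=\partial D\times S$. Let $Q$ be the closed, piecewise smooth surface traced in $M$ by the boundaries of the hexagons.

Suppose first that $v$ is smooth and that $u$ is smooth on a neighbourhood of $U$. Let $A$ and $B$ be their connection forms. Using a cutoff, extend $A$ from a smaller neighbourhood of $U$ to a smooth form on $Y$. Then $\omega-dA$ is closed and has compact support in $V$, where $\omega=dB$. Therefore
$$\omega\wedge\omega=d\big(A\wedge\omega+B\wedge(\omega-dA)\big).$$
The form in brackets equals $A\wedge\omega$ on $U$, and equals $B\wedge\omega-d(A\wedge B)$ on $V$. Applying Stokes' theorem on $Y$, and then on $V\cap M$, gives
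$$4\pi^2e^2=\int_{U\cap M}A\wedge\omega+\int_{V\cap M}B\wedge\omega-\int_QA\wedge B. \tag{5}$$

Formula (5) also holds for our continuous fields, by approximation. Parametrize each stage of each transition to be stationary near its ends. Then $v$ is smooth on $V\cap M$, and can be smoothed on $V$ without changing it there. Replace $u$ by a field which is smooth near $U$ and equals $e^{i\varepsilon}u$ on $U$, with $\varepsilon$ uniformly small. Each circle $\partial D\times\{p\}$ meets $U$ in boundedly many arcs, so the first integral changes by $O(\sup|\varepsilon|)$. The last integral changes by $\int_Qd\varepsilon\wedge B=-\int_Q\varepsilon\,\omega$. Both changes tend to zero with $\sup|\varepsilon|$.

The right side of (5) is the cost (4), taken once around $\partial D$. On the arcs lying in $\partial D_0\cup\partial D_1$, the data are constant and the cost is zero. Each of the other $4h+2$ arcs carries either constant data or a transition. Lemma 2 now gives
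$$4\pi^2|e^2|\le(4h+2)\cdot\tfrac75\pi^2(4g-4),$$
which is the Proposition. ∎

**Proof of the Theorem.** The first inequality follows from (1) and the Proposition. Take $h=\operatorname{cl}(t_a^n)$, divide by $n$, and let $n\to\infty$, through multiples of $10$ if $g=2$. We obtain
$$1\le\Big(12g+\tfrac{28}5(g-1)\Big)\operatorname{scl}(t_a).$$
The coefficient equals $(88g-28)/5$, which is less than $12g+6(g-1)=18g-6$. ∎

**Remark.** For an $S$-bundle $E$ over a closed oriented surface of genus $h\ge1$, omit $D_1$ and its band. The same proof gives $3|\sigma(E)|=|e^2|\le\frac{28}5(g-1)h$. Passing to covers of the base of large degree replaces $h$ by $h-1$. Thus $|\sigma(E)|\le\frac7{15}\chi(E)$, which slightly improves Kotschick's Seiberg–Witten bound $|\sigma(E)|\le\frac12\chi(E)$ [11].
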